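\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{Flat stable interfaces in the two-fluid Hele-Shaw problem are analytic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that flat interfaces are regular in the Hele-Shaw (or Muskat) problem for two fluids of arbitrary viscosities, in every dimension. Solutions are distributional and satisfy the Rayleigh--Taylor sign condition; the interface is not assumed to be a graph or to have finite perimeter. Where the solution is close to a planar front, the interface is an analytic graph whose spatial derivatives of all orders are Lipschitz in time. The estimates are linear in the flatness and depend only on the dimension. When one viscosity vanishes we recover the one phase problem, for which Chang-Lara and Guillen proved a $C^{1,\alpha}$ estimate. The time regularity is optimal and the sign condition cannot be dropped. The proof rests on an integro-differential equation for the interface whose kernel is the Rayleigh--Taylor measure.
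\end{abstract}

\maketitle

\section{Introduction}

Two incompressible fluids in a Hele-Shaw cell move according to Darcy's law \cite{ST}. Let the more viscous fluid have viscosity one and indicator function $\chi$, and let $\mu\in[0,1]$ be the viscosity of the other. Without surface tension there is a common pressure $u$. The two velocities are $ge_n-Du$ and $-\mu^{-1}Du$, where $g\in\R$ accounts for the difference of densities. Conservation of each fluid in $\R^n$, $n\ge2$, reads
\begin{equation}\label{eq:HS}
\p_t\chi=\dv\big(\chi(Du-ge_n)\big),\qquad -\mu\,\p_t\chi=\dv\big((1-\chi)Du\big).
\end{equation}
If $\mu=g=0$ and $u$ vanishes outside the first fluid, this is the one phase problem: $\Delta u=0$ in $\{u>0\}$ and $\p_tu=|Du|^2$ on the free boundary.

We call a solution \emph{stable} if the sum of the two equations has a sign,
\begin{equation}\label{eq:RT}
\Delta u=(1-\mu)\p_t\chi+g\,\p_n\chi\ \ge\ 0.
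\end{equation}
On a smooth interface $\Delta u$ is the jump of the normal derivative of the pressure, so \eqref{eq:RT} is the non-strict Rayleigh--Taylor condition. For $g=0$ and $\mu<1$ it says that the more viscous fluid advances, as it always does in the one phase problem. The reference solutions are the planar fronts
\begin{equation}\label{eq:front}
\chi_0=\one_{\{x_n+Vt>0\}},\qquad u_0=(x_n+Vt)_++\mu Vx_n,\qquad (1-\mu)V+g=1,
\end{equation}
where the last relation fixes the unit of time.

Chang-Lara and Guillen \cite{CG} showed that flat free boundaries of the one phase problem are $C^{1,\alpha}$ in space, by relating them to the fractional heat equation. They asked how far such ideas extend to two-phase problems and to problems without variational structure. Our purpose is to prove the corresponding theorem for \eqref{eq:HS}, for all viscosities and with the optimal regularity.

The starting point is a formal computation. Write $u$ as the Newtonian potential of $\Delta u$ plus a harmonic function. If the interface is the graph of $h$, then at $x=(x',h(x',t))$,
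\begin{equation}\label{eq:formal}
\frac{1+\mu}{2}\,\p_th=\frac1{|\p B_1|}\int\frac{h(y')-h(x')-Dh(x')\cdot(y'-x')}{|x-y|^n}\,d(\Delta u)(y)+(Dh,-1)\cdot F,
\end{equation}
with $F$ smooth in space. The measure $\Delta u$ depends on the whole interface, and no comparison principle between two solutions is available. However, stability makes the kernel nonnegative. This turns out to be enough to compare a weak solution with a smooth, nearly flat barrier.

Our main result follows. Weak solutions and notation are described in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:main}
There are $\e_0,C>0$, depending only on $n$, with the following property. Let $\mu\in[0,1]$, let $V,g$ be as in \eqref{eq:front}, and let $(u,\chi)$ be a stable weak solution of \eqref{eq:HS} in $\{|x+Vte_n|<1,\ -1<t\le0\}$. Suppose that for some $\e\in(0,\e_0)$ and almost every $t$,
\begin{gather}
\chi=\chi_0\quad\text{where }|x_n+Vt|>\e,\label{eq:flatchi}\\
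\frac1{|B_1|}\int_{B_1(-Vte_n)}|u-u_0|\,dx\le\e.\label{eq:flatu}
\end{gather}
Then in $\{|x+Vte_n|<1/2,\ -1/2<t\le0\}$ the function $\chi$ is the indicator of
\[
\{x_n>-Vt-\e\bar u(x',t)\},
\]
where, for every multi-index $\beta$,
\[
\|D^\beta_{x'}\bar u\|_{\Lip(B^{n-1}_{1/2}\times(-1/2,0])}\le C^{|\beta|+1}\beta!\,.
\]
\end{theorem}

For $\mu=g=0$ and $V=1$, the hypothesis $(x_n+t-\e)_+\le u\le(x_n+t+\e)_+$ of \cite[Theorem 1.1]{CG} implies \eqref{eq:flatchi} and \eqref{eq:flatu}. The conclusion there is a H\"older estimate for $D_{x'}\bar u$ with a small exponent. That theorem concerns viscosity solutions, and we compare the two notions in Section \ref{sec:further}. We also show there that $\bar u$ need not be $C^1$ in time, and that Theorem \ref{thm:main} is false without \eqref{eq:RT}.

The pressure need not be close to that of a front if it is bounded and the Rayleigh--Taylor measure does not degenerate at large scales.

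\begin{theorem}\label{thm:bounded}
In Theorem \ref{thm:main}, replace \eqref{eq:flatu} by the assumption that for some $\Lambda\geq1$ and almost every $t$,
\[
\int_{B_1(-Vte_n)}|u-u_0|\,dx\le\Lambda,\qquad \Delta u(\cdot,t)\big(B_s(x',-Vt)\big)\ge\frac{s^{n-1}}{\Lambda}\quad\text{for }|x'|\le\tfrac34,\ 2\e\le s\le\tfrac18.
\]
Then the conclusion holds with the estimate for $\e\bar u$ in place of $\bar u$, and with $\e_0$ and $C$ depending only on $n$ and $\Lambda$.
\end{theorem}

For $\mu=1$ the lower bound follows from \eqref{eq:flatchi}, since then $\Delta u=\p_n\chi$. We do not know whether it can be omitted for $0<\mu<1$.

\subsection{Literature overview}\

\textbf{One fluid.} Regularity of flat or Lipschitz fronts was studied by Choi, Jerison and Kim \cite{CJK1,CJK2} and in \cite{CG}. Sources and drifts were treated by Kim and Zhang \cite{KZ} and Zhang \cite{Zh}. De Silva, Forcillo and Savin \cite{DFS} proved a flatness theorem for the one phase Stefan problem. These works rely on the comparison principle.

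In addition, the time integral of the one phase pressure solves an obstacle problem \cite{EJ}, so the theory of \cite{Ca,KN} applies; see Alazard and Koch \cite{AK} and Collins, Kim and Munoz \cite{CKM}. Spatial analyticity for $\mu=0$ is known in this way, and we claim no novelty for it. The reduction to the obstacle problem is lost when $\mu>0$. The two-phase model of Abedin and Schwab \cite{AS} is different from \eqref{eq:HS}: its interface is a level set of the pressure, and it has a comparison principle.

\textbf{Two fluids.} The Cauchy problem is locally well posed for sufficiently regular interfaces under the strict Rayleigh--Taylor condition \cite{CCG,NP,MP}. It is globally well posed for graphs that are small, or of moderate size, in critical norms controlling the slope \cite{GGPS,Ng}. Stability can be lost in finite time \cite{CCFGL}. For equal viscosities, the sign of the numerator in \eqref{eq:formal} at an extremum gives the maximum principle of C\'ordoba and Gancedo \cite{CoG}. In that case Cameron \cite{Cam} proved that bounded periodic classical solutions with slope at most $L$ acquire a small slope after a time depending on $L$. The Rayleigh--Taylor density is used as an unknown, in the unstable regime, by Luna-Velasco and Mengual \cite{LM}.

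These results concern interfaces that are regular from the outset. We are not aware of an earlier interior regularity theorem for weak solutions of \eqref{eq:HS} with $\mu>0$.

\subsection{Overview of the method}\

\textbf{Comparison.} In Section \ref{sec:comparison} we estimate the amount of fluid that crosses a barrier. The most singular term is absorbed exactly, because a plane subtends half of the full solid angle. The curvature of the barrier leaves an error involving the potential of $\Delta u$, which we remove by an iteration of De Giorgi type.

\textbf{Improvement of flatness.} We truncate the kernel in \eqref{eq:formal} at a small scale $\ell$. The discarded part becomes a smooth forcing plus a damping term of size $1/\ell$. In Section \ref{sec:improvement} the interface is trapped exponentially close to the solution of the resulting linear equation. The scheme follows the spirit of \cite{DS,CG}, but needs neither a Harnack inequality nor compactness. In Section \ref{sec:iteration} we iterate, keeping the information from all larger scales as in Serra's work \cite{Se}.

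\textbf{Analyticity.} In Section \ref{sec:analytic} we fold the two phases onto a half space, in the manner of Kinderlehrer, Nirenberg and Spruck \cite{KNS}, and apply Angenent's parameter trick \cite{An}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $x=(x',x_n)$ and $D'=D_{x'}$. Balls in $\R^n$ and $\R^{n-1}$ are $B_r$ and $B_r^{n-1}$, and
\[
Q_r=B_r\times(-r,0],\qquad Q_r^{n-1}=B_r^{n-1}\times(-r,0].
\]
The norm $\|\cdot\|_{\Lip}$ includes the supremum norm. Unless indicated otherwise, constants depend only on $n$ and on the bound $\Lambda$ introduced below. The fundamental solution of $\Delta$ is $\Phi$.

If $q$ is subharmonic in $B_{2R}$, $c\in\R$ and $p=2n/(2n-1)$, the Riesz decomposition gives
\begin{equation}\label{eq:subh}
R^{1-n}\Delta q(B_R)+R^{-n/p}\|Dq\|_{L^p(B_R)}\le CR^{-n-1}\|q-c\|_{L^1(B_{2R})}.
\end{equation}
The ratio $2$ of the radii can be replaced by any number larger than one.

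\subsection{Weak solutions}

\begin{definition}
A \emph{weak solution} of \eqref{eq:HS} is a pair with $0\le\chi\le1$ and $u,Du\in L^1_{\rm loc}$ that satisfies \eqref{eq:HS} in the sense of distributions.
\end{definition}

Set $\rho=2\chi-1$ and $q=2u-gx_n$, and use $t/(1+\mu)$ as the new time. A stable weak solution then satisfies
\begin{equation}\label{eq:S}
\p_t\rho=\dv(\rho Dq),\qquad \Delta q=A\,\p_t\rho+e\cdot D\rho\ge0,\qquad|\rho|\le1,
\end{equation}
with $A=(1-\mu)/(1+\mu)$ and $e=ge_n$.

From now on a \emph{solution} is a distributional solution of \eqref{eq:S} with $q\in L^\infty_tL^1_x$. We allow any constant $A\in[-1,1]$ and any measurable vector $e=e(t)$ with $|e|\le\Lambda$, and we keep the notation $\chi=(1+\rho)/2$. This class is invariant under rotations, under the scaling $(\rho(rx,rt),\,q(rx,rt)/r)$, under adding a function of $t$ to $q$, and under the exchange of phases
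\begin{equation}\label{eq:swap}
(\rho(x,t),\ q(x,t),\ A)\longmapsto(-\rho(-x,t),\ q(-x,t),\ -A).
\end{equation}

The planar solutions with normal $e_n$ are
\begin{equation}\label{eq:planar}
\rho=\sgn(x_n-X_n),\qquad q=a|x_n-X_n|+c\cdot x,\qquad \dot X=-c,\qquad a=(e+Ac)\cdot e_n,
\end{equation}
where $c(t)\in\R^n$ is bounded and measurable. If $a$ is bounded away from zero, the change of variables
\begin{equation}\label{eq:galileo}
\tilde\rho(x,\tilde t)=\rho(x+X(t),t),\qquad \tilde q(x,\tilde t)=\frac{q(x+X(t),t)-c(t)\cdot x}{a(t)},\qquad d\tilde t=a\,dt
\end{equation}
preserves \eqref{eq:S} and replaces $e$ by $(e+Ac)/a$. It takes \eqref{eq:planar} to $(\sgn x_n,|x_n|)$, up to a function of time.

For almost every $t$, $\sigma_t:=\Delta q(\cdot,t)$ is a nonnegative measure and
\begin{equation}\label{eq:elliptic}
\dv\big((1-A\rho)Dq-\rho e\big)=0.
\end{equation}
By \eqref{eq:subh}, $Dq$ is bounded in $L^1_{\rm loc}$ uniformly in time. We may therefore take $\rho(\cdot,t)$ to be weakly continuous in $t$, up to the final time. If $\zeta$ is Lipschitz and compactly supported in space, then for almost every $t$,
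\begin{align}
\frac d{dt}\int\chi\zeta&=\int\chi\,\p_t\zeta-\int\chi\,D\zeta\cdot Dq-\frac12\int\zeta\,d\sigma_t,\label{eq:I1}\\
\frac12\int\zeta\,d\sigma_t&=A\Big(\frac d{dt}\int\chi\zeta-\int\chi\,\p_t\zeta\Big)-\int\chi\,e\cdot D\zeta.\label{eq:I2}
\end{align}

\begin{definition}
Given a unit vector $\nu$ and $b\in\R$, we say that $\rho(\cdot,t)$ is \emph{$\e$-flat about $(\nu,b)$} in a ball if $\rho=\sgn(x\cdot\nu-b)$ almost everywhere in the part of the ball where $|x\cdot\nu-b|>\e$. The \emph{interface} $\Gamma(t)$ is the set of points with no neighborhood in which $\rho(\cdot,t)\equiv1$ or $\rho(\cdot,t)\equiv-1$.
\end{definition}

If flatness holds on a time interval with $b$ continuous, then by \eqref{eq:S} the measure $\sigma_t$ is supported in the corresponding slab for almost every $t$. We will prove the following statement.

\begin{theorem}\label{thm:sym}
There are $\e_0,C>0$, depending only on $n$ and $\Lambda$, with the following property. Let $(\rho,q)$ be a solution in $Q_1$ with $e\cdot e_n=1$, and let $\e<\e_0$. Suppose that for almost every $t$, $\rho(\cdot,t)$ is $\e$-flat about $(e_n,0)$ in $B_1$ and $\|q(\cdot,t)-|x_n|\|_{L^1(B_1)}\le\e$. Then $\rho=\sgn(x_n-h(x',t))$ in $Q_{1/2}$, and
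\[
\|D_{x'}^\beta h\|_{\Lip(Q^{n-1}_{1/2})}\le C^{|\beta|+1}\beta!\,\e\qquad\text{for every }\beta.
\]
\end{theorem}

The front \eqref{eq:front} is \eqref{eq:planar} with $a=1$ and $c=(1+\mu)Ve_n$. After \eqref{eq:galileo} we have $e=e_n$, whatever $\mu$, $V$ and $g$ are. Thus Theorem \ref{thm:main} follows by applying Theorem \ref{thm:sym} in cylinders of radius $1/4$ centered on the plane.

\subsection{The integro-differential operator}
Fix a smooth radial $\omega\ge0$ with integral one, supported in $\{1/2<|x|<1\}$. For $\ell\in(0,1]$ let $\omega_\ell=\ell^{-n}\omega(\cdot/\ell)$ and
\[
q_\ell=q*\omega_\ell,\qquad k_\ell(x)=\frac1{|\p B_1|\,|x|^n}\int_{|y|>|x|}\omega_\ell(y)\,dy.
\]
The kernel $k_\ell$ is supported in $B_\ell$ and is at most $|\p B_1|^{-1}|x|^{-n}$. By Newton's theorem, $D(\Phi-\Phi*\omega_\ell)=xk_\ell$. Hence
\begin{equation}\label{eq:rep}
Dq(x)=Dq_\ell(x)+\int(x-y)k_\ell(x-y)\,d\sigma_t(y).
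\end{equation}
In particular, for $\ell<\ell'$,
\begin{equation}\label{eq:tail}
\p_nq_\ell(x)-\p_nq_{\ell'}(x)=\int(x_n-y_n)(k_{\ell'}-k_\ell)(x-y)\,d\sigma_t(y).
\end{equation}
Here $k_{\ell'}-k_\ell$ is smooth and supported in $B_{\ell'}$, and its derivatives of order $j$ are bounded by $C_j\ell^{-n-j}$.

The truncated version of $-(-\Delta)^{1/2}$ on $\R^{n-1}$ and the damping coefficient are
\[
L\varphi(x')=2\int\big[\varphi(x'+w)-\varphi(x')-D\varphi(x')\cdot w\big]k_\ell(w,0)\,dw,\qquad\lambda=2\int\omega_\ell(w,0)\,dw=\frac{c_0}\ell,
\]
with $c_0>0$. Note that $|L\varphi(x')|\le C\ell\sup_{B^{n-1}_\ell(x')}|D^2\varphi|$.

\section{Comparison with Flat Barriers}\label{sec:comparison}

In this section and the next, $(\rho,q)$ is a solution in $B_8\times[-1,0]$, $0<\e\le\eta\le1$, and:
\begin{itemize}
\item[(H1)] $\rho(\cdot,t)$ is $\e$-flat about $(e_n,b(t))$ in $B_8$, where $b$ is continuous and $|b|\le1$.
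\item[(H2)] $\inf_{c\in\R}\|q(\cdot,t)-|x_n-b(t)|-c\|_{L^1(B_8)}\le\eta$ for almost every $t$.
\end{itemize}
These imply $\sigma_t(B_4)\le C$ and, for $|x'|\le2$ and $|x_n|\le3$,
\begin{equation}\label{eq:moll}
|Dq_\ell|+|\p_n^2q_\ell-\lambda|\le C(\ell)\big(\eta+|x_n-b(t)|\big).
\end{equation}

\begin{lemma}\label{lem:comparison}
Given $\ell,\delta\in(0,1)$ and $K\ge1$, the following holds if $\eta$ is small enough. Let $T\in(-1,0]$, and let $\varphi$ be Lipschitz in $B_2^{n-1}\times[-1,T]$ and $C^2$ in $x'$. Assume that
\begin{enumerate}
\item[(a)] $|\varphi-b|+|D\varphi|+|D^2\varphi|\le K\e$ and $|\p_t\varphi|\le1$;
\item[(b)] $\varphi\le b-\e$ if $t=-1$ or $|x'|\ge1$;
\item[(c)] $\p_t\varphi-L\varphi+\p_nq_\ell(x',\varphi,t)\le-\delta\e$ almost everywhere in $B_1^{n-1}\times(-1,T)$.
\end{enumerate}
Then $\rho(\cdot,t)=-1$ almost everywhere in $B_8\cap\{|x'|<1,\ x_n<\varphi-\delta\e\}$, for every $t\in[-1,T]$.
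\end{lemma}

By \eqref{eq:swap}, there is an analogous statement for upper barriers.

\begin{proof}
Let $\kappa=K\e$ and $k=k_\ell$. We will choose $s_0\in(0,1)$ small in terms of $K$ and $\delta$, and then $\eta$ small in terms of $s_0$, $\ell$, $K$ and $\delta$. In particular $\kappa\le s_0^2$. All integrals are taken over $B_2^{n-1}\times(-3,3)$.

\emph{Step 1: The fluid beyond the barrier.} Let $l(t)\ge0$ be Lipschitz and nondecreasing, and define
\[
z=\varphi(x',t)-l(t)-x_n,\qquad E(t)=\int\chi z_+,\qquad I(t)=\int_{\{z>0\}}\chi.
\]
Both $\chi$ and $\sigma_t$ vanish in $\{x_n<b-\e\}$. At the remaining points where $z>0$, (a) and (b) give
\[
|x'|<1,\qquad|x_n-b|\le\kappa,\qquad z\le2\kappa.
\]
Thus $z_+$ is an admissible test function in \eqref{eq:I1} and \eqref{eq:I2}, after a cutoff that changes no term. Moreover $E(-1)=0$.

Let $x$ be such a point, and let $\mathcal R(x',y')=\varphi(y')-\varphi(x')-D\varphi(x')\cdot(y'-x')$. Then
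\[
Dz(x)\cdot(y-x)=z(y)-z(x)-\mathcal R,\qquad|\mathcal R|\le\kappa|x-y|^2.
\]
By \eqref{eq:rep},
\begin{equation}\label{eq:flux}
-Dz\cdot Dq=\p_nq_\ell-D\varphi\cdot D'q_\ell+\int\big[z(y)-z(x)-\mathcal R\big]k(x-y)\,d\sigma_t(y).
\end{equation}
By \eqref{eq:moll}, $|D\varphi\cdot D'q_\ell|\le C(\ell)\kappa(\eta+\kappa)$. Also $\p_n^2q_\ell\geq0$ in $\{|x_n-b|\le\kappa\}$, so $\p_nq_\ell(x)\le\p_nq_\ell(x',\varphi)$.

Use a smooth radial cutoff to split $k=k^0+k^1$ into nonnegative parts, with $k^0$ supported in $B_{s_0}$ and $k^1=0$ in $B_{s_0/2}$. The function $y\mapsto\mathcal R\,k^1(x-y)$ has $C^2$ norm at most $C(s_0,\ell)\kappa$. By (H2) we may replace $\sigma_t$ by $\Delta|y_n-b|$ when integrating it. We then replace $x_n-b$ by $0$ and restore the near part of $L$. This gives
\[
\Big|\int\mathcal R\,k^1\,d\sigma_t-L\varphi(x')\Big|\le C(s_0,\ell)\kappa(\eta+\kappa)+C\kappa s_0.
\]
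With our choice of constants, these errors add up to at most $\delta\e/4$.

The rest of the integrand in \eqref{eq:flux} is $(z(y)-z(x))k-\mathcal Rk^0$. It is nonpositive when $z(y)\le z(x)-\kappa|x-y|^2$. Hence it is bounded by $\mathcal K_1+\mathcal K_2$, where
\[
\mathcal K_1=(z(y)-z(x))_+\,k(x-y),\qquad\mathcal K_2=\kappa|x-y|^{2-n}\,\one_{\{|x-y|<s_0,\ z(y)>z(x)-\kappa|x-y|^2\}}.
\]
Since $\sigma_t\ge0$, \eqref{eq:I1} and (c) yield
\begin{equation}\label{eq:energy}
\dot E+\big(\dot l+\tfrac34\delta\e\big)I\le\iint_{\{z(x)>0\}}\chi(x)(\mathcal K_1+\mathcal K_2)\,dx\,d\sigma_t(y)-\frac12\int z_+\,d\sigma_t.
\end{equation}

\emph{Step 2: The solid angle.} We claim that for $y$ in the support of $\sigma_t$,
\begin{equation}\label{eq:angle}
\int_{\{z(x)>0\}}\mathcal K_1\,dx\le\big(\tfrac12+C\kappa s_0\big)z_+(y).
\end{equation}
We may assume $z(y)>0$. Use the coordinates $w=x'-y'$ and $d=z(y)-z(x)\in(0,z(y))$, so that $x-y=(w,\,d+\varphi(y'+w)-\varphi(y'))$. This vector differs from $\bar x=(w,\,d+D\varphi(y')\cdot w)$ by at most $\kappa|w|^2$. Therefore
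\[
|x-y|^{-n}\le(1+C\kappa|w|)|\bar x|^{-n}.
\]
The integral $\int_{\R^{n-1}}d\,|\bar x|^{-n}\,dw$ is the solid angle of a hyperplane, namely $|\p B_1|/2$. Consequently
\[
\int d\,k(x-y)\,dw\le\frac12+C\kappa\int_{|w|<1}\frac{d\,|w|}{(d+|w|)^n}\,dw\le\frac12+C\kappa\sqrt d.
\]
As $d\le2s_0^2$, integrating in $d$ proves \eqref{eq:angle}. Because $\chi\le1$, the leading term of \eqref{eq:angle} is cancelled by the last term of \eqref{eq:energy}.

\emph{Step 3: The curvature error.} Fix $s\in(0,s_0]$. If $|x-y|<s$, $z(x)>0$ and $\mathcal K_2\ne0$, then $0<z(x)<z(y)+\kappa s^2$. Integrating first in $x_n$, we obtain
\[
\int_{\{z(x)>0,\ |x-y|<s\}}\mathcal K_2\,dx\le C\kappa s\big(z_+(y)+\kappa s^2\big)\one_{\{z(y)>-\kappa s^2\}}.
\]
The region $|x-y|\ge s$ contributes at most $P(t)I(t)$ to \eqref{eq:energy}, where
\[
P(t)=\kappa\sup_x\int_{\{s\le|x-y|<s_0,\ z(y)>-\kappa|x-y|^2\}}|x-y|^{2-n}\,d\sigma_t(y).
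\]
Suppose that $\dot l\ge2P$, and put $M=\int_{-1}^T\sigma_t(\{z>-\kappa s^2\})\,dt$. Integrating \eqref{eq:energy} in time gives
\[
E(t)+\int_{-1}^t\big(\tfrac12\dot l+\tfrac34\delta\e\big)I\le C\kappa s_0\int_{-1}^t\!\int z_+\,d\sigma+C\kappa^2s^3M.
\]
On the other hand, \eqref{eq:I2} gives
\[
\int_{-1}^t\!\int z_+\,d\sigma\le2E(t)+2\int_{-1}^t(\dot l+C)I.
\]
If $Ks_0/\delta$ is small, we can absorb this term and get $E(t)+\int_{-1}^t(\dot l+\delta\e)I\le C\kappa^2s^3M$. Inserting this in the last display bounds $\iint z_+\,d\sigma\,dt$ by $C_1\kappa s^3M$, where $C_1=CK/\delta$. We have shown that
\begin{equation}\label{eq:step}
\dot l\ge2P\quad\Longrightarrow\quad\sup_tE\le C\kappa^2s^3M\quad\text{and}\quad\int_{-1}^T\sigma_t(\{z>\kappa s^2\})\,dt\le C_1sM.
\end{equation}

\emph{Step 4: Iteration.} Let $s_j=s_0$ for $j\le n$ and $s_j=2^{n-j}s_0$ for $j>n$. Starting from $\bar l_0=0$, define recursively
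\[
m_j(t)=\sigma_t(\{\varphi-x_n>\bar l_j(t)\}),\qquad M_j=\int_{-1}^Tm_j,
\]
and, for $j\ge1$,
\[
l_j(t)=\bar l_{j-1}(t)+\kappa s_{j-1}^2+\one_{\{j>n\}}\,2\kappa s_j^{2-n}\int_{-1}^tm_{j-1},\qquad\bar l_j=l_j+\kappa s_j^2.
\]
We apply Step 3 with $l=l_j$ and $s=s_j$. Suppose that $s_i\le|x-y|<s_{i-1}$ for some $n<i\le j$, and that $z(y)>-\kappa|x-y|^2$. Then
\[
\varphi(y')-y_n>l_i-\kappa s_{i-1}^2\ge\bar l_{i-1}.
\]
Hence $P\le\sum_{n<i\le j}\kappa s_i^{2-n}m_{i-1}=\dot l_j/2$. In the same way $M\le M_{j-1}$. So \eqref{eq:step} gives $M_j\le C_1s_0M_{j-1}$, and therefore $M_j\le C(C_1s_0)^j$.

If $2^nC_1s_0\le1/2$, it follows that
\[
l_j\le C\kappa s_0^2+2\kappa\sum_{i>n}s_i^{2-n}M_{i-1}\le C(1+C_1^n)Ks_0^2\,\e\le\delta\e,
\]
for $s_0$ small. Finally, by \eqref{eq:step},
\[
\int\chi\,(\varphi-\delta\e-x_n)_+\le C\kappa^2s_j^3M_{j-1}\longrightarrow0
\]
for every $t$. This proves the lemma.
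\end{proof}

\section{Improvement of Flatness}\label{sec:improvement}

We add a hypothesis that controls the influence of distant parts of the interface:
\begin{itemize}
\item[(H3)] $|D_{x'}^j\p_nq_1(x',b(t),t)|\le\e$ for $|x'|\le2$, $1\le j\le3$ and almost every $t$.
\end{itemize}

\begin{lemma}\label{lem:improvement}
For every sufficiently small $\theta>0$ there is $\eta>0$ such that {\rm(H1)--(H3)} imply the following. There are a unit vector $\nu$ and a function $\tilde b$, with Lipschitz constant at most $1/2$, such that $\rho(\cdot,t)$ is $\e\theta^{7/4}$-flat about $(\nu,\tilde b(t))$ in $B_{8\theta}$ for all $t\in[-\theta,0]$.
\end{lemma}

\begin{proof}
Take $\ell=|\log\theta|^{-2}$. Let $F(\cdot,t)$ be the product of
\[
\p_nq_\ell(x',b(t),t)-\p_nq_\ell(0,b(t),t)
\]
with a cutoff that equals one in $B_1^{n-1}$ and is supported in $B_2^{n-1}$. In \eqref{eq:tail} with $\ell'=1$ and $x_n=b$, we have $|x_n-y_n|\le\e$ on the support of $\sigma_t$. Together with (H3), this gives $\|F(\cdot,t)\|_{C^3}\le C\e\ell^{-n-3}$.

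By the L\'evy--Khintchine formula, $L$ generates a semigroup $S_t$ of convolutions with probability measures. Therefore
\[
v(\cdot,t)=-\int_{-1}^t\exp(-\lambda(t-s))\,S_{t-s}F(\cdot,s)\,ds
\]
satisfies
\begin{equation}\label{eq:v}
\p_tv-Lv+\lambda v=-F,\qquad\|v(\cdot,t)\|_{C^3}+\|\p_tv(\cdot,t)\|_{C^1}\le N\e,\qquad N:=C\ell^{-n-3}.
\end{equation}

Let $\hat b$ solve the Carath\'eodory equation
\[
\frac{d\hat b}{dt}=-\p_nq_\ell(0,\hat b,t),\qquad\hat b(-1)=b(-1).
\]
Let $T\in(-1,0]$ be maximal such that $|\hat b-b|\le(N+5)\e$ on $[-1,T]$. By \eqref{eq:moll}, $|d\hat b/dt|\le C(\theta)\eta$ on this interval.

To localize, we use
\[
\psi=\exp(-\lambda(t+1))+(2N+6)\exp\big(c_1(|x'|^2-1)/\ell\big).
\]
For $|x'|\le1$ and $c_1\le1$, applying $L$ to the second summand multiplies its size by at most $Cc_1/\ell$. So we can fix $c_1=c_1(n)$ such that $\p_t\psi-L\psi+\lambda\psi\ge0$ for $|x'|\le1$. For small $\theta$ we also have $\lambda\ge2$, $\psi(0,t)\le2$, and $\psi\le\theta^2$ on $B_{8\theta}^{n-1}\times[-\theta,0]$.

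Consider the barrier
\[
\varphi=\hat b+f,\qquad f=v-\e(\psi+\theta^2).
\]
It satisfies (a) and (b) of Lemma \ref{lem:comparison}, with $K=K(\theta)$, when $\eta$ is small. By \eqref{eq:moll}, for $|x'|\le1$,
\begin{align*}
\p_nq_\ell(x',\varphi)&=\p_nq_\ell(x',b)+\lambda(\hat b+f-b)+O(C(\theta)\eta\e),\\
\p_nq_\ell(0,\hat b)&=\p_nq_\ell(0,b)+\lambda(\hat b-b)+O(C(\theta)\eta\e).
\end{align*}
Subtracting, we find
\begin{align*}
\p_t\varphi-L\varphi+\p_nq_\ell(x',\varphi)&\le\p_tf-Lf+\lambda f+F+C(\theta)\eta\e\\
&\le-\lambda\theta^2\e+C(\theta)\eta\e\le-\theta^2\e.
\end{align*}
Thus Lemma \ref{lem:comparison} applies with $\delta=\theta^2$. Its counterpart applies to the upper barrier $\hat b+v+\e(\psi+\theta^2)$. We conclude that for $|x'|<1$ and $t\le T$,
\begin{equation}\label{eq:trapped}
\rho=\sgn(x_n-\hat b-v)\qquad\text{where }|x_n-\hat b-v|>\e(\psi+2\theta^2).
\end{equation}
Comparing this with (H1) near $x'=0$ gives $|\hat b-b|\le(N+4)\e$ on $[-1,T]$. By continuity, $T=0$.

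On $B_{8\theta}^{n-1}\times[-\theta,0]$, \eqref{eq:v} gives
\[
|v(x',t)-v(0,t)-\xi\cdot x'|\le CN\e\theta^2,\qquad\xi=Dv(0,0).
\]
Since $N$ is a power of $|\log\theta|$ times a constant, $(CN+3)\theta^2\le\theta^{7/4}$ for small $\theta$. The lemma now follows from \eqref{eq:trapped}, with
\[
\nu=\frac{(-\xi,1)}{\sqrt{1+|\xi|^2}},\qquad\tilde b=\frac{\hat b+v(0,\cdot)}{\sqrt{1+|\xi|^2}}.
\]
The Lipschitz constant of $\tilde b$ is at most $C(\theta)\eta\le1/2$.
\end{proof}

\section{H\"older Estimates}\label{sec:iteration}

To iterate Lemma \ref{lem:improvement} we must recover (H2) and (H3) at each scale. The next lemma concerns a fixed time. It remains valid at $A=\pm1$, where \eqref{eq:elliptic} degenerates in one phase.

\begin{lemma}\label{lem:pressure}
Let $q\in W^{1,1}(B_1)$ be subharmonic, let $|\rho|\le1$, and assume \eqref{eq:elliptic}. Let $r\in(0,1)$, and let $\e$ be small. Suppose that
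\[
\|q-|x_n|\|_{L^1(B_1)}\le\e,\qquad|e\cdot e_n-1|\le\e,
\]
and that $\rho=\sgn x_n$ and $\Delta q=0$ in $B_R\cap\{|x_n|>\e R^{3/2}\}$ for all $R\in[r,1]$.

Then for each $R\in[r,1]$ there is a continuous function $l_R$, affine on each side of $\{x_n=0\}$, such that
\begin{equation}\label{eq:twoplane}
|Dl_R|\le C\e^\gamma,\qquad\|q-|x_n|-l_R\|_{L^1(B_R)}\le C\e^\gamma R^{n+1+\gamma/2},\qquad\gamma=\frac1{2n}.
\end{equation}
If in addition $|Dq|\le C$ in $B_{1/2}$, then \eqref{eq:twoplane} holds with $\gamma=1$.
\end{lemma}

\begin{proof}
For $R\ge1/4$ take $l_R=0$. Let $\rho_0=\sgn x_n$ and $w=q-(e\cdot e_n)|x_n|$. Equation \eqref{eq:elliptic} becomes
\[
\dv\big((1-A\rho_0)Dw\big)=\dv G,\qquad G=(\rho-\rho_0)(ADq+e).
\]
Denote the reflection across $\{x_n=0\}$ by a star, and define
\[
w_o=w-w^*,\qquad w_e=w+w^*-A\rho_0w_o.
\]
Since $w_o$ has zero trace on the plane, $Dw_e=(1-A\rho_0)Dw+(1+A\rho_0)Dw^*$. With $\sigma=\Delta q$, it follows that
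\begin{equation}\label{eq:evenodd}
2w=w_e+(1+A\rho_0)w_o,\qquad\Delta w_e=\dv G+(\dv G)^*,\qquad\Delta w_o=\sigma-\sigma^*.
\end{equation}
Moreover,
\[
\int\zeta\,d(\sigma-\sigma^*)=\int\!\int_{-y_n}^{y_n}\p_n\zeta(y',s)\,ds\,d\sigma(y).
\]
So $\sigma-\sigma^*=\dv G_o$ in $B_{1/2}$, where $G_o$ is a vector measure carried by the segments $[y^*,y]$, with $y\in B_{1/2}$ in the support of $\sigma$. If such a segment meets $B_R$ and $R\ge r$, then $|y|<2R$.

Let $S=\sup_{r\le R\le1}R^{-n-1}\inf_c\|w-c\|_{L^1(B_R)}$, which is finite. For $r\le R\le1/4$, \eqref{eq:subh} and H\"older's inequality in the slab give
\begin{align*}
|G_o|(B_R)&\le C\e R^{3/2}\sigma(B_{2R})\le C(1+S)\,\e R^{n+1/2},\\
|G|(B_R)&\le C(1+S)(\e R^{1/2})^\gamma R^n.
\end{align*}
We apply Lemma \ref{lem:campanato} to $w_e$ and $w_o$ in $B_{1/4}$. As $w_o$ is odd, its affine approximation can be taken to be a multiple of $x_n$. By \eqref{eq:evenodd}, we obtain \eqref{eq:twoplane} with an extra factor $1+S$. This implies $S\le C\e^\gamma(1+S)$. So $S\le1$ for small $\e$, which proves \eqref{eq:twoplane}.

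If $Dq$ is bounded, then $|G|(B_R)\le C\e R^{n+1/2}$, and the same argument gives $\gamma=1$.
\end{proof}

\begin{proposition}\label{prop:decay}
Let $(\rho,q)$ be a solution in $B_{16}\times[-1,0]$ with $e\cdot e_n=1$ and $0\in\Gamma(0)$. Suppose that $\rho(\cdot,t)$ is $\e$-flat about $(e_n,0)$ in $B_{16}$, and that $\|q(\cdot,t)-|x_n|\|_{L^1(B_{16})}\le\e$. If $\e$ is small, there is $\e_1\le C\e$ such that for every $R\in(0,1]$ the following holds.
\begin{itemize}
\item[$(\mathrm P_R)$] There are a unit vector $\nu_R$ and a continuous function $b_R:[-R,0]\to[-R,R]$ such that $\rho(\cdot,t)$ is $\e_1R^{3/2}$-flat about $(\nu_R,b_R(t))$ in $B_{8R}$, for all $t\in[-R,0]$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\theta$ be a small constant, to be fixed below, and let $\e_1=\theta^{-3/2}\e$. Then $(\mathrm P_R)$ holds for $R\in[\theta,1]$, with $\nu_R=e_n$ and $b_R=0$. It suffices to show that if $(\mathrm P_R)$ holds for all $R\in[r,1]$, then $(\mathrm P_{\theta r})$ holds. The constants $C$ in this proof do not depend on $\theta$.

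If $R/2\le R'\le R$, the slabs given by $(\mathrm P_R)$ and $(\mathrm P_{R'})$ both separate the two phases in $B_{8R'}$. Hence
\begin{equation}\label{eq:planes}
|\nu_R-\nu_{R'}|\le C\e_1R^{1/2},\qquad|b_R-b_{R'}|\le C\e_1R^{3/2}\quad\text{on }[-R',0].
\end{equation}
Sum these estimates over dyadic scales. For $t\in[-r,0]$ and $R\in[r,2]$, we find that $\rho(\cdot,t)$ is $C\e_1R^{3/2}$-flat in $B_{8R}$ about the single plane $(\nu_r,b_r(t))$. Also $|\nu_r-e_n|+|b_r|\le C\e_1$.

Rotate the coordinates so that $\nu_r$ becomes $e_n$, and put $x_t=b_r(t)e_n$. For almost every $t\in[-r,0]$, Lemma \ref{lem:pressure} applies in $B_{10}(x_t)$ and gives
\begin{equation}\label{eq:H2}
\inf_c\|q-|x_n-b_r|-c\|_{L^1(B_R(x_t))}\le C\e_1^{1/(2n)}R^{n+1}\qquad\text{for }r\le R\le10.
\end{equation}
In particular $\sigma_t(B_R(x_t))\le CR^{n-1}$ for $r\le R\le5$.

Now let $|x'|\le2r$, $1\le j\le3$ and $r\le R\le1/2$. The flatness, the mass bound and \eqref{eq:tail} give
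\[
|D_{x'}^j(\p_nq_R-\p_nq_{2R})(x',b_r,t)|\le C\,\e_1R^{3/2}\,R^{-n-j}\,R^{n-1}=C\e_1R^{1/2-j}.
\]
For $R\in(1/2,1]$ we have $|D^j_{x'}\p_nq_R(x',b_r,t)|\le C\e_1$, because $q$ is within $C\e_1$ of $|x_n-b_r|$ in $L^1(B_{12})$. Summing over $R=2^ir$, we obtain
\begin{equation}\label{eq:H3}
|D_{x'}^j\p_nq_r(x',b_r,t)|\le C\e_1r^{1/2-j}.
\end{equation}

By \eqref{eq:H2} and \eqref{eq:H3}, the rescaled solution $(\rho(rx,rt),\,q(rx,rt)/r)$ satisfies (H1) and (H3) with flatness $C_2\e_1r^{1/2}$. It satisfies (H2) with $\eta=C\e_1^{1/(2n)}$. Fix $\theta$ so small that Lemma \ref{lem:improvement} applies and $C_2\theta^{1/4}\le1$, and then take $\e$ small. Back in the original scale, the lemma gives flatness
\[
C_2\e_1r^{3/2}\theta^{7/4}\le\e_1(\theta r)^{3/2}\qquad\text{in }B_{8\theta r}.
\]
Since $0\in\Gamma(0)$, we have $|b_{\theta r}(0)|\le\e_1(\theta r)^{3/2}$. The Lipschitz bound then gives $|b_{\theta r}|\le\theta r$.
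\end{proof}

\begin{corollary}\label{cor:holder}
Under the hypotheses of Theorem \ref{thm:sym}, $\rho=\sgn(x_n-h(x',t))$ in $Q_{4/5}$, where $h$ is Lipschitz. Let $q^\pm$ be the restrictions of $q$ to $\{\pm(x_n-h)>0\}\cap B_{4/5}$. Then for almost every $t$,
\begin{equation}\label{eq:C1a}
\|h\|_{C^{1,1/2}}+\|\p_th\|_{C^{1/2}}+\|Dq^\pm\mp e_n\|_{C^{1/2}}\le C\e,
\end{equation}
with norms taken in space. On the interface, with $\mathsf n=(-Dh,1)$ and $e=(e',1)$,
\begin{equation}\label{eq:jump}
\mathsf n\cdot(Dq^++Dq^-)=-2\p_th,\qquad\mathsf n\cdot(Dq^+-Dq^-)=2-2A\p_th-2e'\cdot Dh.
\end{equation}
\end{corollary}

\begin{proof}
After a fixed dilation, Proposition \ref{prop:decay} applies at every $x_0\in\Gamma(t_0)$ with $(x_0',t_0)\in Q^{n-1}_{7/8}$. By \eqref{eq:planes}, $\nu_R$ converges to a vector $\nu$ with $|\nu-e_n|\le C\e$, and
\[
|(x-x_0)\cdot\nu|\le C\e|x-x_0|^{3/2}\qquad\text{for }x\in\Gamma(t_0)\text{ near }x_0.
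\]
So a vertical line meets $\Gamma(t_0)$ at most once. It meets it at least once, because $\rho$ has different values above and below the slab. Hence $\Gamma(t_0)$ is the graph of a function with $\|h(\cdot,t_0)\|_{C^{1,1/2}}\le C\e$, and $\rho=\sgn(x_n-h)$. The bound $|b_R|\le R$ shows that $h$ is Lipschitz in time.

For almost every $t$, Lemma \ref{lem:pressure} now applies at every point of $\Gamma(t)$, relative to the tangent plane and with arbitrarily small $r$. Let $x$ be at a small distance $d$ from $\Gamma(t)$, and let $x_0$ be a nearest point of $\Gamma(t)$. The function $q$ is harmonic in $B_{d/2}(x)$, and this ball lies on one side of the tangent plane at $x_0$. Interior estimates and \eqref{eq:twoplane} with $R=2d$ give $|Dq(x)|\le C$. Away from the interface, interior estimates alone suffice.

We may therefore repeat the argument with $\gamma=1$, in a slightly smaller ball. It gives
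\[
|Dq^\pm(x)\mp e_n|\le C\e,\qquad|D^2q(x)|\le C\e d^{-1/2}.
\]
These imply the bound for $Dq^\pm$ in \eqref{eq:C1a}. The two equations in \eqref{eq:S} then reduce to \eqref{eq:jump}, and the first of these gives the bound for $\p_th$.
\end{proof}

\section{Analyticity}\label{sec:analytic}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
\emph{Step 1: Folding.} Subtract a function of time so that $q(0,h(0,t),t)=0$. Then $q^\pm\mp x_n$ is bounded by $C\e$ in $C^{1,1/2}$, and $q$ is continuous across the interface. For $|x'|<3/4$ and $0\le x_n\le1/10$, define $U$ and $W$ by
\[
q^+(x',U+x_n,t)=q^-(x',U-x_n,t)=x_n+W.
\]
On the interval $|U-h|\le x_n$, the difference of the first two expressions changes sign and has derivative $2+O(\e)$ in $U$. So $U$ is well defined and equals $h$ on $\{x_n=0\}$. By implicit differentiation, $Z=(U,W)$ is bounded by $C\e$ in $L^\infty_tC^{1,1/2}_x$. At the corresponding points,
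\[
\p_nq^\pm=\pm\frac{1+\p_nW}{1\pm\p_nU},\qquad D'q^\pm=D'W-\p_nq^\pm\,D'U.
\]
Pull back the divergence free fields $Dq^\pm$ by the maps $x\mapsto(x',U\pm x_n)$. We obtain the divergence free fields
\[
J^\pm=\big((1\pm\p_nU)D'q^\pm,\ \pm(\p_nq^\pm-D'U\cdot D'q^\pm)\big).
\]
They are fixed rational functions of $DZ$, and $J^\pm=e_n+DW\mp DU+O(|DZ|^2)$. Define
\[
\mathcal A(DZ)=\tfrac12(J^--J^+),\qquad\mathcal B(DZ)=\tfrac12(J^++J^-)-e_n.
\]
Their linear parts are $DU$ and $DW$. By \eqref{eq:jump},
\begin{equation}\label{eq:folded}
\begin{aligned}
&\dv\mathcal A=\dv\mathcal B=0&&\text{for }x_n>0,\\
&\mathcal A_n=\p_tU,\qquad\mathcal B_n=-A\p_tU-e'\cdot D'U&&\text{for }x_n=0.
\end{aligned}
\end{equation}

\emph{Step 2: Functional setting.} Let $\Sigma=(\R/2\pi\mathbb Z)^{n-1}\times(0,1)$, let $\Sigma_0$ be its bottom, and let $t\in(-1,0)$. Test functions $\zeta\in C^1(\overline\Sigma)$ vanish at $x_n=1$. We use two complex Banach spaces.
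\begin{itemize}
\item $\mathcal X$ consists of the pairs $(U,W)\in L_t^\infty C^{1,1/2}(\overline\Sigma)$ that vanish at $x_n=1$, such that the trace of $U$ on $\Sigma_0$ vanishes at $t=-1$ and has time derivative in $L^\infty_tC^{1/2}$.
\item $\mathcal Y$ consists of the pairs of time dependent functionals $\zeta\mapsto\int_\Sigma F\cdot D\zeta$ with $F\in L^\infty_tC^{1/2}(\overline\Sigma)$. It carries the quotient norm.
\end{itemize}
Boundary integrals with $C^{1/2}$ densities have this form, since $\int_{\Sigma_0}f\zeta=-\int_\Sigma f(x')\p_n\zeta$. For small $Z\in\mathcal X$, define $\mathcal N(Z)\in\mathcal Y$ by
\[
\langle\mathcal N(Z),\zeta\rangle=\Big(\int_\Sigma\mathcal A\cdot D\zeta+\int_{\Sigma_0}\p_tU\,\zeta,\ \ \int_\Sigma\mathcal B\cdot D\zeta-\int_{\Sigma_0}(A\p_tU+e'\cdot D'U)\zeta\Big).
\]
By Lemma \ref{lem:linear}, the linearization $\mathcal L$ of $\mathcal N$ at zero is an isomorphism.

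Multiply our solution $Z$ by a cutoff that is supported in $\{|x'|<3/4,\ x_n<1/10,\ t>-3/4\}$ and equals one in
\[
\mathcal O=\{|x'|<2/3,\ 0\le x_n<1/20,\ -2/3<t\le0\}.
\]
We obtain $\tilde Z\in\mathcal X$ such that $\tilde Z$ and $\mathcal F:=\mathcal N(\tilde Z)$ have norms at most $C\e$. By \eqref{eq:folded}, $\mathcal F$ vanishes on test functions supported in $\mathcal O$.

\emph{Step 3: The parameter trick.} Let $\psi(x,t)$ be smooth, compactly supported in $\mathcal O$, and equal to one for $(x',t)\in Q_{1/2}^{n-1}$ and $x_n=0$. For small $\tau\in\R^{n-1}$ set
\[
\Psi_\tau(x,t)=x+\psi(x,t)(\tau,0),\qquad Z^\tau=\tilde Z\circ\Psi_\tau.
\]
Then $\|Z^\tau\|_{\mathcal X}\le C\e$. Since $\zeta\circ\Psi_\tau^{-1}-\zeta$ is supported in $\mathcal O$, we have $\langle\mathcal F,\zeta\circ\Psi_\tau^{-1}\rangle=\langle\mathcal F,\zeta\rangle$.

Testing the identity $\mathcal N(\tilde Z)=\mathcal F$ with $\zeta\circ\Psi_\tau^{-1}$ and changing variables gives
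\[
\mathcal N_\tau(Z^\tau)=\mathcal F.
\]
Here $\mathcal N_\tau$ is obtained from $\mathcal N$ by three substitutions. All gradients are multiplied by $(D\Psi_\tau)^{-1}$. Both integration measures are multiplied by $1+\tau\cdot D'\psi$. Finally, $\p_tU$ is replaced by $\p_tU-\p_t\psi\,DU(D\Psi_\tau)^{-1}(\tau,0)$.

These expressions are rational in $\tau$ and $DZ$, and $C^{1/2}$ is a Banach algebra. So $\mathcal N_\tau(Z)$ is holomorphic in a fixed neighborhood of the origin in $\mathbb C^{n-1}\times\mathcal X$, with
\[
\mathcal N_\tau(0)=0,\qquad\|D\mathcal N_\tau(Z)-\mathcal L\|\le C(|\tau|+\|Z\|).
\]
Hence, for a fixed $r_0>0$ and complex $|\tau|<r_0$, the map
\[
Z\longmapsto Z-\mathcal L^{-1}(\mathcal N_\tau(Z)-\mathcal F)
\]
is a contraction of the ball of radius $r_0$ in $\mathcal X$. Its fixed point is holomorphic in $\tau$ and has norm at most $C\e$. By uniqueness, it equals $Z^\tau$ for real $\tau$.

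On $Q^{n-1}_{1/2}$, the trace of the first component of $Z^\tau$ is $h(x'+\tau,t)$. Its Lipschitz norm is controlled by the norm of $\mathcal X$. Cauchy's estimates at $\tau=0$ complete the proof.
\end{proof}

\section{Further results}\label{sec:further}

\subsection{Fronts with variable speed and shear}
The change of variables \eqref{eq:galileo} is bi-Lipschitz in time. So Theorem \ref{thm:sym} applies near every strictly stable planar solution.

\begin{corollary}\label{cor:variable}
Let $a,c,X$ be as in \eqref{eq:planar}, with $\Lambda^{-1}\le a\le\Lambda$ and $|c|\le\Lambda$. Let $(\rho,q)$ be a solution in $\{|x-X(t)|<1,\ -1<t\le0\}$. Suppose that $\rho(\cdot,t)$ is $\e$-flat about $(e_n,X_n(t))$, and that $q(\cdot,t)$ is within $\e$ of the pressure in \eqref{eq:planar} in $L^1$, up to a constant. If $\e$ is small, the conclusion of Theorem \ref{thm:sym} holds for $\rho(x+X(t),t)$.
\end{corollary}

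The choice $A=1$, $e=0$, $c=ae_n$ gives the one phase fronts with variable slope considered in \cite[Section 6]{CG}. Here the slope need not be continuous.

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
As before, we pass to \eqref{eq:S} with $e=e_n$ and with $\rho$ flat about $(e_n,0)$. Now $q$ is only bounded in $L^\infty_tL^1_x$. In the notation of the proof of Lemma \ref{lem:pressure}, the measures $G$ and $G_o$ have mass at most $C\e^{1/(2n)}$ in $B_{7/8}$. Subtracting their potentials, we find harmonic functions $H_e$ and $H_o$, even and odd respectively, within $C\e^{1/(2n)}$ of $w_e$ and $w_o$ in $L^1(B_{7/8})$. They are measurable in $t$ and bounded in $C^2(B_{3/4})$. Put $H=(H_e+H_o)/2$.

Fix a point $(x_0',t_0)$ of the smaller cylinder. Let $Y(t)\in\{x_n=0\}$ solve
\[
\dot Y=-(D'H(Y,t),0),\qquad Y(t_0)=(x_0',0),
\]
and set $c=DH(Y(t),t)$ and $a=1+Ac_n$. Let $s$ be a small constant, and assume $\e^{1/(2n)}\le s^{n+2}$. By \eqref{eq:evenodd} and Taylor's formula,
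\begin{equation}\label{eq:taylor}
\inf_{c'\in\R}\|q-a|x_n|-c\cdot x-c'\|_{L^1(B_s(Y))}\le Cs^{n+2}.
\end{equation}
Testing $\Delta q$ with a cutoff gives $\sigma_t(B_{s/2}(Y))\le C(a_++s)s^{n-1}$. The assumed lower bound therefore gives $a\ge1/C$ for small $s$.

It remains to control the vertical motion of the planar front \eqref{eq:planar} defined by $c$. Let $\zeta=\zeta_0((x-Y(t))/s)$, where $\zeta_0\ge0$ is a cutoff in $B_1$ that equals one near the origin and is independent of $x_n$ near $\{x_n=0\}$. Test the first equation of \eqref{eq:S} with $\zeta$. Replacing $\rho$ by $\rho_0$ costs at most $C(s)\e^{1/(2n)}$. Moreover, $\int\rho_0\zeta$ is constant in time, and by \eqref{eq:taylor},
\[
-\int\rho_0\,D\zeta\cdot Dq=\int\rho_0\,q\,\Delta\zeta=2c_n\int_{\{x_n=0\}}\zeta+O(s^n).
\]
For $\e$ small in terms of $s$, it follows that $|\int_t^{t_0}c_n|\le Cs^2$ whenever $0\le t_0-t\le s$.

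So the solution of $\dot X=-c$ with $X(t_0)=Y(t_0)$ stays within $Cs^2$ of $Y$. After rescaling by $s/2$, the hypotheses of Corollary \ref{cor:variable} hold with flatness $Cs$. We fix $s$ small, apply the corollary, and let $(x_0',t_0)$ vary.
\end{proof}

\subsection{Viscosity solutions}
Classical one phase solutions are stable weak solutions. For the injection problem, weak and viscosity solutions are identified in \cite{KM}.

For a continuous local viscosity solution satisfying the hypothesis of \cite[Theorem 1.1]{CG}, one can argue as follows. By that theorem, in a smaller cylinder the free boundary is a graph $h$ with $Dh$ H\"older continuous in space and time. Schauder estimates bound $u(\cdot,t)$ in $C^{1,\alpha}$ up to the graph. Since $u$ is continuous, $Du$ is continuous there in $(x,t)$.

Suppose that a smooth graph touches $h$ at a point, and let $d$ be the distance to it on the fluid side. Then $(|Du|\pm\delta)d\mp Cd^2$, with $|Du|$ evaluated at that point, touches $u$ from above or from below, respectively. Letting $\delta\to0$ gives
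\[
\p_th=-|Du|\sqrt{1+|Dh|^2}
\]
in the viscosity sense. The right side is continuous, so the equation holds classically. Thus $u$ is a weak solution and Theorem \ref{thm:main} applies to it. Our weak solutions may be discontinuous in time, but we make no claim about discontinuous viscosity solutions.

\subsection{Eventual regularity}
Let $\mu=1$ and $V=0$. Consider a solution in $\R^n\times(0,T)$ whose interface is a graph with $|h|\le1$, with the usual pressure $u=(x_n)_++\p_n\Phi*(\chi-\chi_0)$. The integral of $|\p_n\Phi|$ over a horizontal plane is $1/2$, so $|u-u_0|\le1$. Theorem \ref{thm:main} at scale $t$ gives
\[
|Dh(\cdot,t)|\le C/t\qquad\text{for }1/\e_0<t<T.
\]
In contrast with \cite{Cam}, the waiting time does not depend on the earlier slopes.

\subsection{Optimality}
In \eqref{eq:planar}, take $e=e_n$ and $c=c_n(t)e_n$, where $c_n$ is any measurable function with $|c_n|\le\e$. The hypotheses of Theorem \ref{thm:sym} hold with flatness $C\e$, and $\p_th=-c_n$. So neither the Lipschitz regularity in time nor the linear dependence on $\e$ can be improved.

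Next, let $\rho=\rho(x_n)$ be any measurable function with values $\pm1$ that equals $\sgn x_n$ for $|x_n|>\e$. Let $q=\int_0^{x_n}\rho$. This pair solves both equations in \eqref{eq:S}, with $e=e_n$ and any $A$, and $|q-|x_n||\le2\e$. Only the sign condition can fail. The interface may consist of three planes, or even have positive measure. So stability cannot be omitted from Theorem \ref{thm:main}.

\section{Appendix}

\subsection{Approximation by affine functions}

\begin{lemma}\label{lem:campanato}
Let $\alpha\in(0,1)$ and $\Delta f=\dv G$ in $B_1$, where $G$ is a vector measure. Suppose that $\|f\|_{L^1(B_1)}\le\delta$ and $|G|(B_R)\le\delta R^{n+\alpha}$ for $R\in[r,1]$. Then for every $R\in[r,1]$ there is an affine function $l$ with
\[
|Dl|\le C\delta,\qquad\|f-l\|_{L^1(B_R)}\le C\delta R^{n+1+\alpha},
\]
where $C=C(n,\alpha)$.
\end{lemma}

\begin{proof}
We may assume $R\le1/4$. Write $f=f_0+f_1+f_2$, where
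\[
f_1=D\Phi*(G\one_{B_{2R}}),\qquad f_2=D\Phi*(G\one_{B_1\setminus B_{2R}}).
\]
Then $f_0$ is harmonic, with $\|f_0\|_{L^1(B_1)}\le C\delta$. Also
\[
\|f_1\|_{L^1(B_R)}\le CR\,|G|(B_{2R})\le C\delta R^{n+1+\alpha}.
\]
Summing over dyadic annuli gives $|Df_2|\le C\delta$ and $|D^2f_2|\le C\delta R^{\alpha-1}$ in $B_R$. Take $l$ to be the first order Taylor polynomial of $f_0+f_2$ at the origin.
\end{proof}

\subsection{The linearized problem}

\begin{lemma}\label{lem:linear}
The operator $\mathcal L:\mathcal X\to\mathcal Y$ of Section \ref{sec:analytic} is an isomorphism, and $\|\mathcal L^{-1}\|\le C(n,\Lambda)$.
\end{lemma}

\begin{proof}
We use the Schauder theory for $\Delta U=\dv F$ in $\Sigma$. If $F\in C^{1/2}$ and the Dirichlet data are in $C^{1,1/2}$, there is a unique solution in $C^{1,1/2}(\overline\Sigma)$, with the corresponding estimate \cite[Theorems 8.33 and 8.34]{GT}.

At each time, subtract from $U$ and $W$ the solutions with zero Dirichlet data that account for the right hand sides. What remains is harmonic. Its traces $h$ and $w$ on $\Sigma_0$ must satisfy
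\[
\p_th+\mathcal Th=f_1,\qquad h(\cdot,-1)=0,\qquad\mathcal Tw=f_2+A\p_th+e'\cdot Dh.
\]
Here $f_1,f_2\in L^\infty_tC^{1/2}$ are controlled by the data, and $\mathcal T$ is the Fourier multiplier $|\xi|\coth|\xi|$. This is a smooth symbol of order one, bounded below by $\max(1,|\xi|)$.

Let $\Delta_j$, $j\ge0$, be the Littlewood--Paley projections. Integrating by parts in the Fourier representation of the kernels gives
\begin{gather*}
\|\exp(-t\mathcal T)\Delta_jf\|_\infty\le C\exp(-c\,2^jt)\|\Delta_jf\|_\infty,\\
\|\mathcal T^{\pm1}\Delta_jf\|_\infty\le C2^{\pm j}\|\Delta_jf\|_\infty.
\end{gather*}
For noninteger $s>0$, the $C^s$ norm is equivalent to $\sup_j2^{js}\|\Delta_jf\|_\infty$; see \cite[Chapter 2]{BCD}. Duhamel's formula therefore gives $h\in L^\infty_tC^{1,1/2}$. Then $\p_th=f_1-\mathcal Th$ belongs to $L^\infty_tC^{1/2}$, and finally $w\in L^\infty_tC^{1,1/2}$, all with the required bounds. Uniqueness follows by taking Fourier coefficients.
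\end{proof}

\end{document}
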